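\documentclass[12pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{natbib}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\sP}{\mathbb{P}}
\newcommand{\sR}{\mathbb{R}}
\newcommand{\gN}{\mathcal{N}}
\newcommand{\gX}{\mathcal{X}}
\newcommand{\gC}{\mathcal{C}}
\newcommand{\gD}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\negl}{\mathrm{negl}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\title{Online Sparse PCA Needs $\min(k^2,d)$ Samples, not $k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Suppose we observe $n$ iid samples from $\gN(0,\theta^2v_0v_0^\top+I_d)$, where the unit vector $v_0$ has $k$ nonzero entries of equal size. About $k\log d/\theta^4$ samples determine $v_0$, but all known efficient methods need roughly $\min(k^2,d)/\theta^4$. We prove, with no complexity assumption, that streaming algorithms cannot close this gap. Let $k=d^{\kappa+o(1)}$ with $0<\kappa<1$. If $n\theta^4\le \min(k^2,d)\,d^{-\epsilon}$, then every algorithm with $d^{1+o(1)}$ bits of memory and $d^{o(1)}$ passes has vanishing overlap with $v_0$, whatever its running time. If $n\theta^4\ge \min(k^2,d)\,d^{\epsilon}$, one pass recovers $\pm v_0$ exactly. For weak spikes we determine the effect of every memory size $s=d^{\sigma+o(1)}$, $1\le\sigma<2$. The threshold for $n\theta^4$ is then $\min(d,k^2,kd/\sqrt s)\,d^{o(1)}$. For weak spikes and $\sigma<2-2\kappa$ we also find the exact constant: as $n\theta^4/(k^2\log d)\to\gamma$, the best achievable overlap jumps from $0$ to $1$ at $\gamma_*=4\big(\sqrt{1-\sigma/2}-\sqrt\kappa\big)^2$.
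\end{abstract}

\section{Introduction}\label{sec:intro}

We study the estimation of the leading eigenvector $v_0$ of the spiked covariance matrix $\Sigma=\theta^2v_0v_0^\top+I\in\sR^{d\times d}$ \citep{johnstone2001} from a stream of iid samples $X_1,\dots,X_n\sim\gN(0,\Sigma)$. An online method, such as the algorithm of \citet{oja1982}, keeps about $d$ numbers and discards each sample after using it. \citet{dey2026} recently located the phase transition of Oja's algorithm from a random start. With the best step size, it occurs at $n\approx d\log d/\theta^4$.

\medskip

Many applications have far fewer samples than dimensions. The usual remedy is to assume that $v_0$ has only $k\ll d$ nonzero entries. Exhaustive search then needs just $O(k\log d/\theta^4)$ samples. Online algorithms can match this number if they start from a vector already correlated with $v_0$ \citep{yang2015}. Without such a start, the best known online methods are Oja's algorithm, which ignores sparsity, and diagonal thresholding \citep{johnstone2009}, which needs order $k^2\log d/\theta^4$ samples.

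\medskip

Can a better update rule, or repeated use of the data, do substantially better? The corresponding question for polynomial time is a central example of a conjectured gap between statistics and computation. The evidence there is conditional, or applies to particular families of methods. For memory-bounded algorithms one can hope for a proof, but the available lower bound for growing $k$ \citep{garg2026} is vacuous once the memory can hold one vector in $\sR^d$.

\medskip

We show that the answer is no. Let $k=d^{\kappa+o(1)}$, and consider all algorithms that make $d^{o(1)}$ passes with $s=d^{\sigma+o(1)}$ bits of memory. Our results are as follows.

\begin{enumerate}
\item With near-linear memory ($\sigma=1$), the best achievable overlap $|\langle\hat v,v_0\rangle|$ passes from $0$ to $1$ at
\begin{align*}
n=\min(k^2,d)\,d^{o(1)}/\theta^4 .
\end{align*}
This holds for every constant $\theta$, and also for polynomially small $\theta$.

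\item For weak spikes, $\theta^4\le k/d$, and every $1\le\sigma<2$, the transition is at
\begin{align*}
n=\min\big(d,\;k^2,\;kd/\sqrt s\big)\,d^{o(1)}/\theta^4 .
\end{align*}

\item If $\sigma<2-2\kappa$ and $\theta^4\le s^{-1/2}$, the transition is sharp. It occurs at
\begin{align*}
n=(1+o(1))\,4\Big(\sqrt{1-\sigma/2}-\sqrt\kappa\Big)^2\,\frac{k^2\log d}{\theta^4}.
\end{align*}
\end{enumerate}
In each case one pass suffices above the threshold. The algorithms combine known ideas, and our main contribution is the lower bound.

\medskip

The lower bound cannot be obtained simply by showing that the memory holds little information about $v_0$. Knowing about $k^2/(n\theta^4)$ coordinates of the support is already enough to finish the job. On the other hand, an algorithm can acquire more information than this, in a useless form, by storing raw samples. We therefore keep a separate account for each coordinate. While few coordinates have exhausted their accounts, the posterior of the support is spread out. While it is spread out, the algorithm cannot aim its memory at the support, so few accounts are exhausted. Section \ref{sec:proofs} turns these two implications into a proof.

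\section{Related Works}\label{sec:related}

\paragraph{Sparse PCA.} Ordinary PCA needs $n>d/\theta^4$ for nonzero overlap, by the phase transition of \citet{bbp2005}. Diagonal thresholding was introduced by \citet{johnstone2009} and analyzed further by \citet{amini2009}. Covariance thresholding removes its logarithmic factor when $k$ is of order $\sqrt d$ \citep{deshpande2016}. \citet{ding2024} and \citet{holtzman2020} trade running time for samples by searching over small subsets of the support. Our Lemma \ref{lemma:search} is their idea applied to a submatrix that fits in memory. Evidence for a barrier at $k^2$ comes from reductions from planted clique \citep{berthet2013,brennan2019}, and from lower bounds for a semidefinite relaxation \citep{krauthgamer2015}, low-degree polynomials \citep{ding2024} and local Markov chains \citep{benarous2023}.

\paragraph{Online sparse PCA.} The guarantees of \citet{yang2015} and the exact dynamics of \citet{wang2016} assume an informative initialization. \citet{kumar2024} threshold the output of randomly initialized Oja's algorithm and obtain the minimax error in linear space. In our model their assumptions require $n$ to be at least of order $d/\theta^4$. Our results show that a warm start, or a sample size far above $k/\theta^4$, is necessary for such guarantees in near-linear memory.

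\paragraph{Memory lower bounds.} The closest work is by \citet{garg2026}. For detecting a nonnegative $k$-sparse spike of small constant strength with $R$ passes, they prove $Rsn=\Omega(d^{0.99}/k)$. We treat estimation, in the range $s\ge d$ where the algorithms above operate. \citet{shamir2014} and \citet{dagan2018} prove memory lower bounds for finding one correlated pair of coordinates, which corresponds to $k=2$. \citet{dudeja2024} prove unconditional tradeoffs between memory, passes and samples for tensor PCA and related problems, and we use their computational model.

Several of our tools have precedents. Viewing a stream as a communication protocol goes back to \citet{ams1999}. \citet{barnes2020} bound the Fisher information of a message by its length. Our accounts for individual coordinates resemble the individual privacy accounting of \citet{feldman2021}. Lemma \ref{lemma:spread} is related to bounds for randomly sampled submatrices \citep{rudelson2007}, but it does not assume independent sampling.

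\paragraph{Notations.} We write $\|\cdot\|$ for the Euclidean and operator norms, $\preceq$ for the positive semidefinite order, and $M_+$ for the positive part of a symmetric matrix $M$. Logarithms are natural, and limits are taken as $d\to\infty$. The constants $c,C$ may depend on fixed parameters but not on $d$ or the algorithm. A quantity is \emph{negligible}, written $\negl$, if it is $O(d^{-a})$ for every fixed $a$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. All such bounds below are uniform, so we may intersect $d^{O(1)}$ of these events.

\section{Main Results}\label{sec:main}

Let $x$ be uniform among the vectors in $\{0,\pm1\}^d$ with exactly $k$ nonzero entries, and let $v_0=x/\sqrt k$. The samples are iid $\gN(0,\Sigma_x)$, where
\begin{align*}
\Sigma_x=I+\lambda xx^\top,\qquad \lambda=\theta^2/k .
\end{align*}
An \emph{$(s,R)$-algorithm} reads $X_1,\dots,X_n$ in order, $R$ times, and keeps $s$ bits between consecutive samples. Each new state is an arbitrary measurable function of the old state and the current sample. This function may depend on the time, on $(d,k,\theta,n)$, and on a random seed independent of $x$ and the data. The output is a unit vector $\hat v$ determined by the final state and the seed.

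Throughout, $\theta$ is bounded above, and
\begin{align}\label{eqn:scaling}
k=d^{\kappa+o(1)},\qquad \theta^4=d^{-\omega+o(1)},\qquad s=d^{\sigma+o(1)},\qquad R=d^{o(1)},
\end{align}
where $0<\kappa<1$, $\omega\ge0$ and $1\le\sigma<\min(2,1+\kappa+\omega)$. Constant $\theta$ corresponds to $\omega=0$. Beyond the upper limit on $\sigma$, the memory can hold either the sample covariance matrix or enough samples for exhaustive search.

\subsection{Main Inequality}

Let $\gX$ be the set of vectors in $\{0,\pm1\}^d$ with at most $k$ nonzero entries. Write $S(x)$ for the support of $x$, and $x^{-j}$ for $x$ with its $j$th entry set to zero. Given a measure $\mu$ on $\gX$ and a number $\rho>0$, call a coordinate $j\in S(x)$ \emph{free} in $x$ if
\begin{align*}
\mu(x)\le\rho\,\mu(x^{-j}).
\end{align*}
When $\mu$ is a posterior, this says that $j$ looks unlikely to be in the support even to someone who knows the rest of $x$. For a matrix $G\succeq0$, put
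\begin{align*}
q_G(x)=x^\top Gx+\sum_{j\in S(x)}G_{jj}.
\end{align*}
The second term is included so that
\begin{align}\label{eqn:q_delete}
q_G(x^{-j})\le 2q_G(x)\qquad\text{for all } j\in S(x).
\end{align}
Our first lemma says that a vector with few non-free coordinates cannot align with a given matrix.

\begin{lemma}\label{lemma:spread}
Fix $\delta>0$ and let $d$ be large enough in terms of $\delta$. Let $\mu$ be a measure on $\gX$ of total mass $|\mu|\le1$, and let $\rho,J>0$. Let $\beta$ be the mass of those $x$ that have more than $J$ non-free coordinates in $S(x)$. If $0\preceq G\preceq\Lambda I$ and $u\ge d^\delta\Lambda(\rho^2d+J)$, then
\begin{align*}
\sum_x\mu(x)\,q_G(x)\one\{q_G(x)>u\}\le 32\rho|\mu|\tr G+4\Lambda k(\beta+d^{-5}).
\end{align*}
If also $u\ge d^\delta(\Lambda+\rho\tr G)$, the term $32\rho|\mu|\tr G$ may be omitted.
\end{lemma}

\subsection{Main Theorems}

Define the exponents
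\begin{align*}
\nu_*=\min\{1,\;2\kappa,\;1+\kappa-\sigma/2\},\qquad \nu_-=\min\{\nu_*,\;1+2\kappa+\omega-\sigma\}.
\end{align*}
Both exceed $\kappa$, the exponent of exhaustive search. When $\sigma=1$, both equal $\min(1,2\kappa)$.

\begin{theorem}[Subcritical phase]\label{thm:sub}
Suppose $n\theta^4=d^{\nu+o(1)}$ with $\nu<\nu_-$. Then every sequence of $(s,R)$-algorithms satisfies $\langle\hat v,v_0\rangle\stackrel{p}{\to}0$.
\end{theorem}

\begin{theorem}[Supercritical phase]\label{thm:super}
Suppose $n\theta^4=d^{\nu+o(1)}$ with $\nu>\nu_*$. Then a one-pass algorithm with $O(d^\sigma\log d)$ bits of memory satisfies $\sP(\hat v=\pm v_0)\to1$.
\end{theorem}

When $\sigma<2-2\kappa$ we have $\nu_*=2\kappa$. For weak spikes, the next theorem locates this transition up to a factor $1+o(1)$. Define
\begin{align*}
\gamma_*\equiv\gamma_*(\kappa,\sigma)=4\Big(\sqrt{1-\sigma/2}-\sqrt\kappa\Big)^2 .
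\end{align*}

\begin{theorem}[Sharp threshold]\label{thm:sharp}
Suppose $\sigma<2-2\kappa$, $\omega\ge\sigma/2$, and $n\theta^4/(k^2\log d)\to\gamma\in(0,\infty)$.
\begin{enumerate}
\item[(a)] If $\gamma<\gamma_*$, every sequence of $(s,R)$-algorithms satisfies $\langle\hat v,v_0\rangle\stackrel{p}{\to}0$.
\item[(b)] If $\gamma>\gamma_*$, a one-pass polynomial-time algorithm with $O(d^\sigma\log d)$ bits of memory satisfies $\sP(\hat v=\pm v_0)\to1$. This part holds for all $\omega\ge0$.
\end{enumerate}
\end{theorem}

\subsection{Properties of $\nu_*$ and $\gamma_*$}

\begin{lemma}\label{lemma:match}
We have $\nu_-=\nu_*$ if and only if $\sigma\le\max(1+\omega,\,2\kappa+2\omega)$.
\end{lemma}

\begin{proof}
The number $1+2\kappa+\omega-\sigma$ is smaller than $1$, $2\kappa$ and $1+\kappa-\sigma/2$ exactly when $\sigma$ exceeds $2\kappa+\omega$, $1+\omega$ and $2\kappa+2\omega$, respectively.
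\end{proof}

Thus Theorems \ref{thm:sub} and \ref{thm:super} match for near-linear memory at every signal strength in (\ref{eqn:scaling}). They match for every memory size when $\omega\ge1-\kappa$. For constant $\theta$ and $\kappa>1/2$, they match for all $s\le k^2$, and the threshold stays at $d^{1+o(1)}$ throughout that range.

\medskip

The constant $\gamma_*$ has a simple meaning. The memory can hold the covariance matrix of about $\sqrt s$ coordinates. At $\gamma_*$, the $\sqrt s$ coordinates of largest sample variance begin to include members of the support. The calculation is of the kind familiar from sparse normal mixtures \citep{donoho2004}. As $\sigma$ increases to $2-2\kappa$, $\gamma_*$ decreases to zero, and from that point on the exponent $\nu_*$ decreases instead.

\subsection{Comparison with Oja's algorithm and offline sparse PCA}

Theorem \ref{thm:sub} covers every iteration that stores $d^{o(1)}$ vectors with $d^{o(1)}$ bits per entry. Examples are Oja's algorithm with any step sizes and thresholding rule, the truncated power method, and multi-epoch SGD. If the sample size is polynomially below $\min(k^2,d)/\theta^4$, all of them need polynomially many passes. For $k\ge\sqrt d$, none of them can use sparsity to improve on the sample size of Oja's algorithm by a polynomial factor in $d^{o(1)}$ passes. Offline, sparsity saves a factor of about $d/k$.

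\medskip

Two questions remain open. Our exponents do not match when $\sigma>\max(1+\omega,2\kappa+2\omega)$, and we do not prove Theorem \ref{thm:sharp}(a) for constant $\theta$. Both restrictions arise because the proof lets the estimator see many past memory states. For stronger spikes, these states can together hold enough raw data for exhaustive search.

\section{Proofs and Auxiliary Lemmas}\label{sec:proofs}

We first prove the main inequality, then the lower bounds, and finally the upper bounds.

\begin{proof}[Proof of Lemma \ref{lemma:spread}]
Write $q=q_G$, and let $\Phi(u)$ be the sum to be bounded. Note that $q\le2\Lambda k$ and $\|Gx\|^2\le\Lambda q(x)$. We derive a recursion valid for every $u\ge16\Lambda J$.

Suppose that $q(x)>u$ and that $x$ has at most $J$ non-free coordinates. In the sum $q(x)=\sum_{j\in S(x)}[x_j(Gx)_j+G_{jj}]$, these coordinates contribute at most $\sqrt{J\Lambda q(x)}+J\Lambda\le q(x)/2$. Hence
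\begin{align*}
q(x)\le2\sum_{j\text{ free}}\big(|(Gx^{-j})_j|+2G_{jj}\big).
\end{align*}
Use $\mu(x)\le\rho\mu(x^{-j})$ in each term and substitute $y=x^{-j}$. Each pair $(y,j)$ arises from at most two vectors $x$, so
\begin{align*}
\Phi(u)\le2\Lambda k\beta+4\rho\sum_y\mu(y)\sum_{j\in D(y)}\big(|(Gy)_j|+2G_{jj}\big).
\end{align*}
Here $D(y)$ is the set of $j\notin S(y)$ for which $q(y+e_j)>u$ or $q(y-e_j)>u$.

If $q(y)>u/4$, the inner sum is at most
\begin{align*}
\sqrt{d\Lambda q(y)}+2\tr G\le2\sqrt{d\Lambda/u}\;q(y)+2\tr G.
\end{align*}
If $q(y)\le u/4$, every $j\in D(y)$ satisfies $u<2q(y)+3G_{jj}$, and so $G_{jj}>u/6$. Then $|(Gy)_j|\le\sqrt{G_{jj}q(y)}\le2G_{jj}$. In this case the inner sum is at most $4\tr G$, and it is empty if $u\ge6\Lambda$. We obtain
\begin{align*}
\Phi(u)&\le8\rho\sqrt{d\Lambda/u}\;\Phi(u/4)+16\rho|\mu|\tr G+2\Lambda k\beta,\\
\Phi(u)&\le\big(8\rho\sqrt{d\Lambda/u}+32\rho\tr G/u\big)\,\Phi(u/4)+2\Lambda k\beta\qquad\text{if }u\ge6\Lambda.
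\end{align*}
Iterate the first inequality $\lceil15/\delta\rceil$ times for the first claim, and the second inequality for the second claim. For large $d$, the conditions on $u$ hold at every step, and each coefficient of $\Phi$ is at most $d^{-\delta/3}\le1/2$. The bound $\Phi\le2\Lambda k$ finishes the proof.
\end{proof}

\paragraph{From streams to transcripts.} For the lower bounds we may fix the seed, so the algorithm is deterministic. We also change the prior. Let $\pi$ be the law on $\gX$ under which $|S(x)|=j$ with probability proportional to $2^j$, $0\le j\le k$, and $x$ is uniform given $j$. For $i\in S(x)$,
\begin{align}\label{eqn:prior}
\frac{\pi(x)}{\pi(x^{-i})}=\frac{|S(x)|}{d-|S(x)|+1}\le\frac{2k}{d}.
\end{align}
Since $\pi(|S(x)|=k)\ge1/2$, it suffices to prove $\langle\hat v,x\rangle^2/k\stackrel{p}{\to}0$ under $\pi$.

Fix $0<\delta<\kappa/20$, and define
\begin{align*}
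\tau=n\lambda^2,\qquad B=\lfloor kd^{-\delta}/\theta^4\rfloor,\qquad \eta=B\lambda^2\le d^{-\delta}/k .
\end{align*}
We will only need the range $1/k\le\tau\le d^{o(1)}$. There $n\ge d^\delta B$, so after increasing $n$ by a factor $1+o(1)$ we may assume $n=mB$. Split the data into blocks $X^1,\dots,X^m\in\sR^{B\times d}$, with samples as rows. The algorithm reads one block at each of $T=Rm$ steps. Let $w(t)$ be the block read at step $t$. We record the state after every step.

During the first pass we record some more. For each $i\in[d]$, let
\begin{align*}
L_{w,i}=\frac{\lambda}{2(1+\lambda)}\sum_{b=1}^B(X^w_{bi})^2-\frac B2\log(1+\lambda)
\end{align*}
be the log-likelihood ratio of variance $1+\lambda$ against variance $1$ in column $i$. We record $L_{w,i}$ rounded up to the set $\{-1,-1+1/m,\dots,1\}\cup\{\infty\}$. This takes $O(d\log d)$ bits per step. We enlarge $s$ to include these bits and to ensure $s\ge d$, which does not change $\sigma$. Given $\Gamma\ge1$, call $i$ \emph{flagged} at time $t$ if its rounded values, summed over $w\le t'$, exceed $\log\Gamma$ for some $t'\le\min(t,m)$.

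Let $\Pi_t$ be the \emph{transcript} of everything recorded in the first $t$ steps. The inputs that produce a given transcript form a product set $A_{1,t}\times\cdots\times A_{m,t}$. At step $t$ only the factor $w=w(t)$ changes. The set $A_{w,t-1}$ is cut into at most $2^s$ cells, determined by $\Pi_{t-1}$, and $A_{w,t}$ is the cell containing $X^w$. Consequently, given $(x,\Pi_t)$, the blocks are independent and block $w$ is conditioned to lie in $A_{w,t}$. We ignore cells of Lebesgue measure zero.

We write $P_\Sigma,E_\Sigma$ for probability and expectation when the samples have covariance $\Sigma$, and $P_x,E_x$ when $\Sigma=\Sigma_x$. The symbols $\sP,\E$ also average over $x\sim\pi$. Both lower bounds follow from the next statement.

\begin{proposition}\label{prop:master}
Let $1/k\le\tau\le d^{o(1)}$ and $\rho=d^{2\delta}\Gamma k/d$. Assume that
\begin{enumerate}
\item[(A1)] $k\,\Gamma^{-\alpha}\exp(\alpha(\alpha+1)\tau/4)\to0$ for some fixed $\alpha>0$;
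\item[(A2)] $\tau\rho^2(d+\tau s)\le d^{-9\delta}$;
\item[(A3)] either $\tau(1+\rho s/B)\le d^{-9\delta}$ or $\tau^2\rho ks/B\le d^{-9\delta}$.
\end{enumerate}
Then $\sP(\langle\hat v,x\rangle^2>kd^{-\delta})\to0$ for every unit vector $\hat v$ determined by $\Pi_T$.
\end{proposition}

Note that (A2) implies $\rho\le1$. The proof takes four lemmas.

\paragraph{Splitting the noise.} Write each block as
\begin{align*}
X=Y+Z/\sqrt2,
\end{align*}
where the rows of $Y$ are iid $\gN(0,\Sigma-I/2)$ and $Z$ is an independent standard Gaussian matrix. All dependence on $\Sigma$ is through $Y$. Let $Q_y(A)$ be the probability that $y+Z/\sqrt2\in A$. Conditioning on $A$ will mean conditioning on $X\in A$.

For $i\in[d]$, define $\xi_i^\circ\in\sR^d$ by
\begin{align*}
\xi^\circ_{ij}=B^{-1/2}\sum_{b=1}^BZ_{bi}Z_{bj}\quad(j\ne i),\qquad \xi^\circ_{ii}=0 .
\end{align*}
Let $\Omega$ be the event that $\|Z_N\|^2\le B\log^2d$ for every set $N$ of at most $B$ columns. The standard bound $\sP(\|Z_N\|>2\sqrt B+u)\le e^{-u^2/2}$, with a union bound over at most $(d+1)^B$ sets, shows that $\Omega$ holds w.o.p. Put $\xi_i=\xi_i^\circ\one_\Omega$, so that $\|\xi_i\|\le d^{O(1)}$ always.

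For $i\in S(x)$ and $z\in[0,1]$, let $\Sigma^z_{x,i}$ be $\Sigma_x$ with the off-diagonal entries of row and column $i$ multiplied by $z$. Thus $\Sigma^1_{x,i}=\Sigma_x$ and $\Sigma^0_{x,i}=\Sigma_{x^{-i}}+\lambda e_ie_i^\top$. Let $\gD(x)$ consist of $\Sigma_x$, all the $\Sigma^z_{x,i}$, and all the $\Sigma_{x^{-i}}$. With $\varphi_\Sigma$ denoting the density of $Y$, put
\begin{align*}
\Theta_x(y)=\sup_{\Sigma\in\gD(x)}\big|\log\varphi_\Sigma(y)-\log\varphi_{\Sigma_x}(y)\big| .
\end{align*}
A block is so short that one coordinate of $x$ barely affects it. The next lemma shows that this stays true after conditioning on the transcript.

\begin{lemma}\label{lemma:regular}
W.o.p., for all $w$ and $t$, we have $\Theta_x(Y^w)\le0.1$ and $Q_{Y^w}(A_{w,t})\ge e^{-2Rs}$. Also w.o.p., every $A=A_{w,t}$ satisfies the following, for all $\Sigma\in\gD(x)$ and $i\in[d]$.
\begin{enumerate}
\item[(a)] $0.8\le P_\Sigma(A)/P_x(A)\le1.2$.
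\item[(b)] $E_\Sigma[\phi\mid A]\le2E_x[\phi\mid A]+\negl\cdot\sup\phi$ for every function $\phi(Y,Z)\ge0$.
\item[(c)] $E_\Sigma[\|\xi_i^\circ-\xi_i\|^2\mid A]\le\negl$, and $E_x[\langle\xi_i,x\rangle^2\mid A]\le2k\log^4d$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $\gD(x)$ lies on at most $2k$ segments $\Sigma_x+u\Delta$, $0\le u\le1$, with $\|\Delta\|_F^2\le2k\lambda^2$. On such a segment $M_u=\Sigma_x+u\Delta-I/2\succeq I/2$, and the derivative of the log-density of $Y$ is
\begin{align*}
\frac12\sum_{b=1}^B\Big(Y_b^\top M_u^{-1}\Delta M_u^{-1}Y_b-\tr(M_u^{-1}\Delta)\Big).
\end{align*}
Under $P_x$ its mean is $O(B\|\Delta\|_F^2)=O(d^{-\delta})$. Its centered part is a centered quadratic form in standard Gaussians, whose matrix has Frobenius norm $O(d^{-\delta/2})$. Its sub-exponential norm is therefore $O(d^{-\delta/2})$. Applying Jensen's inequality to the integral over $u$ and summing over the segments gives $E_x\exp(cd^{\delta/2}\Theta_x)\le Ck$. In particular, $\Theta_x\le0.1$ w.o.p.

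By Bernstein's inequality, $\langle\xi_i^\circ,x\rangle/\sqrt k$ has bounded sub-exponential norm. Hence the event
\begin{align*}
F=\{\Theta_x>0.1\}\cup\Omega^c\cup\Big\{\max_i\langle\xi_i^\circ,x\rangle^2>k\log^4d\Big\}
\end{align*}
has negligible probability. Let $\mathcal E=e^{\Theta_x}(1+\sum_i\|\xi_i^\circ\|^2)\one_F$. By H\"older's inequality, $\epsilon_d=\max_xE_x\mathcal E$ is negligible. Now $E_x[\mathcal E\mid A_{w,t}]$ is the conditional expectation, given $(x,\Pi_t)$, of the value of $\mathcal E$ on block $w$. By Markov's inequality it is at most $\sqrt{\epsilon_d}$ w.o.p. This implies (a)--(c), because the density of $P_\Sigma$ with respect to $P_x$ is at most $e^{\Theta_x}$, and lies in $[e^{-0.1},e^{0.1}]$ outside $F$.

Finally, suppose $w=w(t)$. Given $(x,\Pi_{t-1},Y^w)$, a cell $A'$ is selected with probability $Q_{Y^w}(A')/Q_{Y^w}(A_{w,t-1})$. So each visit to block $w$ multiplies $\E[1/Q_{Y^w}(A_{w,t})]$ by at most $2^s$. This expectation is thus at most $2^{Rs}$, and Markov's inequality gives the bound on $Q_{Y^w}$.
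\end{proof}

Set $\Lambda=32\log^2d$. Let $a_i(A,y)$ and $C_i(A,y)$ be the mean and covariance of $\xi_i$ given $y+Z/\sqrt2\in A$. Define
\begin{align*}
K_i(A,y)=a_ia_i^\top+(C_i-\Lambda I)_+ .
\end{align*}
This matrix does not depend on $x$, and
\begin{align}\label{eqn:sandwich}
a_ia_i^\top\preceq K_i(A,y)\preceq\E[\xi_i\xi_i^\top\mid y+Z/\sqrt2\in A]\preceq K_i(A,y)+\Lambda I .
\end{align}
When $A$ is the whole space, $a_i=0$ by the sign symmetry of column $i$, and $C_i\preceq I$. So $K_i=0$ in that case.

\begin{lemma}\label{lemma:trace}
If $N\subset[d]$ and $|N|\le B$, then $\sum_{i\in N}\tr K_i(A,y)\le3\Lambda\big(1+\log(1/Q_y(A))\big)$.
\end{lemma}

\begin{proof}
Stack the vectors with $i\in N$ into $\xi^\circ$, $\xi$ and $a$. Let $H$ be a uniformly random subset of $[d]$, and let $\zeta^H_{ij}=\xi^\circ_{ij}\one\{i\in H,\,j\notin H\}$. Then $\xi^\circ$ is the average of $4\zeta^H$ over $H$. Given $H$ and the columns $Z_H$, the vector $4\zeta^H$ is a centered Gaussian with covariance at most $16\|Z_{N\cap H}\|^2I/B$. This is at most $\Lambda I/2$ on an event that depends only on $Z_H$ and contains $\Omega$. Jensen's inequality therefore gives, for every convex $F\ge0$,
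\begin{align*}
\E F(\xi)\le F(0)+\E F\big(\sqrt{\Lambda/2}\,g\big),
\end{align*}
where $g$ is a standard Gaussian vector. For a vector $h$ and an orthogonal projection $P$, we get
\begin{align*}
\E e^{\langle h,\xi\rangle}\le2e^{\Lambda\|h\|^2/4},\qquad \E e^{\|P\xi\|^2/(2\Lambda)}\le2e^{\rank(P)/2}.
\end{align*}
Let $D=1+\log(1/Q_y(A))$. Conditioning on $y+Z/\sqrt2\in A$ increases these expectations by a factor of at most $1/Q_y(A)$. Another use of Jensen's inequality yields
\begin{align*}
\langle h,a\rangle\le D+\Lambda\|h\|^2/4,\qquad \E[\|P\xi\|^2\mid y+Z/\sqrt2\in A]\le2\Lambda D+\Lambda\rank(P).
\end{align*}
Taking $h=2a/\Lambda$ gives $\|a\|^2\le\Lambda D$. Now let $P$ be the direct sum of the projections onto the eigenspaces of the $C_i$ with eigenvalues above $\Lambda$. This gives $\sum_{i\in N}\tr(C_i-\Lambda I)_+\le2\Lambda D$.
\end{proof}

\paragraph{An account for each coordinate.} At step $t$, with $w=w(t)$, define
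\begin{align*}
\bar K_{i,t}=\E[K_i(A_{w,t},Y^w)\mid x,\Pi_{t-1},Y^w],\qquad G_{i,t}=\big(\bar K_{i,t}-K_i(A_{w,t-1},Y^w)\big)_+ .
\end{align*}
The expectation is over $Z^w$ alone. Thus $G_{i,t}$ is a function of $(\Pi_{t-1},Y^w)$ that \emph{does not involve $x$}. Its $i$th row and column vanish. By (\ref{eqn:sandwich}) and the tower property, $\bar K_{i,t}\preceq K_i(A_{w,t-1},Y^w)+\Lambda I$. Hence
\begin{align*}
0\preceq G_{i,t}\preceq\Lambda I .
\end{align*}
Moreover $\tr G_{i,t}\le\tr\bar K_{i,t}$, and the choice of cell has entropy at most $s$. So Lemmas \ref{lemma:regular} and \ref{lemma:trace} give, w.o.p.,
\begin{align}\label{eqn:trace}
\sum_{i\in N}\tr G_{i,t}\le W:=12\Lambda Rs\qquad\text{whenever }|N|\le B .
\end{align}
Write $q_{i,t}=q_{G_{i,t}}$. For every $x\in\gX$, the account of coordinate $i$ is
\begin{align*}
V_{i,t}(x)=\eta\sum_{u=1}^tE_x[q_{i,u}(x)\mid\Pi_{u-1}].
\end{align*}
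While its account is small, a coordinate has little influence on the likelihood of the transcript.

\begin{lemma}\label{lemma:cavity}
W.o.p., the following holds for all $t$ and all $i\in S(x)$. If $i$ is not flagged at time $t$ and $V_{i,t}(x)\le2d^{-\delta}$, then $P_x(\Pi_t)\le d^\delta\,\Gamma\,P_{x^{-i}}(\Pi_t)$.
\end{lemma}

\begin{proof}
Fix $x$ and $i\in S(x)$, and work under $P_x$. Abbreviate $V_t=V_{i,t}(x)$ and $\Delta V_t=V_t-V_{t-1}$, and write $P^z,E^z$ for the covariance $\Sigma^z_{x,i}$. Define
\begin{align*}
U_{w,t}=\eta\,E_x[x^\top K_i(A_{w,t},Y^w)x\mid\Pi_t]\ge0 .
\end{align*}
We have $U_{w,0}=0$, and $U_{w,t}$ changes only when $w=w(t)$. In that case the definition of $G_{i,t}$ gives
\begin{align}\label{eqn:drift}
E_x[U_{w,t}\mid\Pi_{t-1}]\le U_{w,t-1}+\Delta V_t .
\end{align}

\emph{Step 1: the effect of one message.} For any measurable $A'$, the function $y\mapsto Q_y(A')$ is smooth with bounded derivatives. For $j\ne i$,
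\begin{align*}
\partial_{y_{bi}}\partial_{y_{bj}}Q_y(A')=2\,\E\big[Z_{bi}Z_{bj}\one\{y+Z/\sqrt2\in A'\}\big].
\end{align*}
Differentiating $P^z(A')=E^zQ_Y(A')$ in the covariance of $Y$, by the Gaussian interpolation formula, gives
\begin{align*}
\partial_z\log P^z(A')=2\sqrt\eta\;x_i\,E^z[\langle\xi_i^\circ,x\rangle\mid A'].
\end{align*}
Let $w=w(t)$ and $A=A_{w,t-1}$. Let $p_t^z(A')=P^z(A')/P^z(A)$ be the law of the next cell $A'$. The squared norm of $\partial_z\sqrt{p_t^z}$ is one quarter of the variance of $\partial_z\log P^z(A')$ under $p_t^z$. Also, $E^z[\xi_i\mid A']=E^z[a_i(A',Y)\mid A']$. By Jensen's inequality and (\ref{eqn:sandwich}),
\begin{align*}
\big\|\partial_z\sqrt{p_t^z}\big\|^2\le2\eta\,E^z[x^\top K_i(A',Y)x\mid A]+2\eta k\,E^z[\|\xi_i^\circ-\xi_i\|^2\mid A].
\end{align*}
Apply Lemma \ref{lemma:regular}(b) and (c), integrate over $z$, and use (\ref{eqn:drift}). W.o.p., for all $t$,
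\begin{align}\label{eqn:hellinger}
h_t^2:=\Big\|\sqrt{p_t^1}-\sqrt{p_t^0}\Big\|^2\le4\,(U_{w(t),t-1}+\Delta V_t)+\negl .
\end{align}

\emph{Step 2: repeated passes.} Let $\bar u=2d^{-\delta}\log^4d$ and $\bar U_{w,t}=\min(U_{w,t},\bar u)$. By (\ref{eqn:sandwich}) and Lemma \ref{lemma:regular}(c), w.o.p.\ $\bar U_{w,t}=U_{w,t}$ for all $w,t$. By concavity, $\bar U$ also satisfies (\ref{eqn:drift}).

Put $c_r=(1+1/R)^{-r}/(R\bar u)$ for $0\le r\le R$, so that $c_0/3\le c_r\le c_0$. We have $e^y\le1+(1+1/R)y$ for $0\le y\le1/R$. If step $t$ is the $r$th visit to block $w$, it follows that
\begin{align*}
E_x[\exp(c_r\bar U_{w,t})\mid\Pi_{t-1}]\le\exp\big(c_{r-1}(\bar U_{w,t-1}+\Delta V_t)\big).
\end{align*}
Let $r(w,t)$ be the number of visits to $w$ up to time $t$. Then $\exp(\sum_wc_{r(w,t)}\bar U_{w,t}-c_0V_t)$ is a supermartingale starting at $1$. By the maximal inequality, w.o.p.,
\begin{align*}
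\sum_wU_{w,t}\le3V_t+3R\bar u\log^2d\qquad\text{for all }t.
\end{align*}
The term $U_{w(t),t-1}$ in (\ref{eqn:hellinger}) equals its value at the start of the current pass. Summing (\ref{eqn:hellinger}) one pass at a time, we conclude that w.o.p.
\begin{align}\label{eqn:hellinger_sum}
V_t\le2d^{-\delta}\quad\Longrightarrow\quad\sum_{u\le t}h_u^2\le d^{-\delta+o(1)}\le1 .
\end{align}

\emph{Step 3: the likelihood ratio.} For each fixed $a\ge1$ there is a constant $C_a$ such that
\begin{align*}
y^{1+a}\one\{y\le2\}\le1+(1+a)(y-1)+C_a(\sqrt y-1)^2\qquad\text{for all }y\ge0 .
\end{align*}
Let $y_u$ be the ratio $p_u^1/p_u^0$ at the selected cell. Averaging the last inequality against $p_u^0$ shows that
\begin{align*}
\prod_{u\le t}y_u^a\,\one\{y_u\le2\}\,e^{-C_ah_u^2}
\end{align*}
is a supermartingale under $P^1=P_x$. By Lemma \ref{lemma:regular}(a), w.o.p.\ all $y_u\le2$. Also $\prod_{u\le t}y_u=P_x(\Pi_t)/P^0(\Pi_t)$. By (\ref{eqn:hellinger_sum}) and the maximal inequality, the probability that this ratio exceeds $d^\delta$ at some time with $V_t\le2d^{-\delta}$ is at most $e^{C_a}d^{-a\delta}+\negl$. Since $a$ is arbitrary, this probability is negligible.

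Finally, $\Pi_t$ depends only on the first $\min(t,m)$ blocks. On these blocks the density of $P^0$ with respect to $P_{x^{-i}}$ is $\exp(\sum_wL_{w,i})$. If $i$ is not flagged, this is at most $\Gamma$ on every input that produces $\Pi_t$. Hence $P^0(\Pi_t)\le\Gamma P_{x^{-i}}(\Pi_t)$.
\end{proof}

\paragraph{Few accounts are exhausted.} We would like to stop the process when too many accounts become large. However, discarding $x^{-j}$ while keeping $x$ would make $j$ non-free in $x$. We therefore use a weight that loses at most a constant factor when a coordinate is deleted. Set
\begin{align*}
\ell=\lceil5/\delta\rceil,\qquad u_0=d^{-2\delta}/\tau,\qquad u_1=d^{-3\delta}/\tau,\qquad J=d^{-5\delta}/\tau,\qquad b_*=d^{-6\delta}/\tau .
\end{align*}
The increasing function $\psi(q)=q\min\{1,(q/u_0)^\ell\}$ satisfies
\begin{align}\label{eqn:psi}
q\le u_0+\psi(q),\qquad \psi(2q)\le2^{\ell+1}\psi(q),\qquad \psi(q)\le q\one\{q>u_1\}+kd^{-5}.
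\end{align}
For every $x\in\gX$, define
\begin{align*}
V'_{i,t}(x)&=\eta\sum_{u=1}^tE_x[\psi(q_{i,u}(x))\mid\Pi_{u-1}],\qquad
b_t(x)=\sum_{i\in S(x)}\min\{1,\,d^\delta V'_{i,t}(x)\},\\
f_t(x)&=\Big(\frac{b_*}{\max\{b_*,b_t(x)\}}\Big)^{\ell}\;\one\{\text{no }i\in S(x)\text{ is flagged at time }t\}.
\end{align*}
Call $i\in S(x)$ \emph{exposed} at time $t$ if $V'_{i,t}(x)\ge d^{-\delta}$. At most $b_t(x)$ coordinates are exposed. Since $\eta T=R\tau$, a coordinate that is not exposed has $V_{i,t}(x)\le R\tau u_0+d^{-\delta}\le2d^{-\delta}$.

\begin{lemma}\label{lemma:free}
Fix $t$ and $w$, and define the random measure $\mu(x')=f_t(x')\,\sP(x=x'\mid\Pi_t,Y^w)$ on $\gX$. W.o.p., either $f_t(x)=0$ or every $j\in S(x)$ that is not exposed at time $t$ is free in $x$. Moreover, the mass $\beta$ in Lemma \ref{lemma:spread} satisfies $\E\beta\le2d^{-5}$.
\end{lemma}

\begin{proof}
Work on the events of Lemmas \ref{lemma:regular} and \ref{lemma:cavity}, and let $j\in S(x)$. By (\ref{eqn:q_delete}), (\ref{eqn:psi}) and Lemma \ref{lemma:regular}(b),
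\begin{align*}
V'_{i,t}(x^{-j})\le2^{\ell+2}V'_{i,t}(x)+\negl\qquad\text{for every }i.
\end{align*}
Hence $b_t(x^{-j})\le2^{\ell+2}b_t(x)+\negl$. Since $b_*\ge1/d$, and deleting a coordinate cannot add a flagged one to the support, we get $f_t(x)\le Cf_t(x^{-j})$.

With $A=A_{w,t}$, Bayes' rule gives
\begin{align*}
\mu(x')\ \propto\ f_t(x')\cdot\pi(x')\cdot P_{x'}(\Pi_t)\cdot\frac{\varphi_{\Sigma_{x'}}(Y^w)}{P_{x'}(A)} .
\end{align*}
Suppose that $f_t(x)>0$ and $j$ is not exposed. Compare the four factors at $x$ and at $x^{-j}$. Their ratios are at most $C$, $2k/d$, $d^\delta\Gamma$ and $2$, by the previous paragraph, (\ref{eqn:prior}), Lemma \ref{lemma:cavity} and Lemma \ref{lemma:regular}, respectively. The product is at most $\rho$ for large $d$, so $j$ is free.

Finally, $\E\beta$ is the expectation of $f_t(x)$ on the event that $x$ has more than $J$ non-free coordinates. Therefore
\begin{align*}
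\E\beta\le\E[f_t(x)\one\{b_t(x)>J\}]+\negl\le(b_*/J)^\ell+\negl\le2d^{-5}.
\end{align*}
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:master}]
We first show that no coordinate of the support is flagged, with probability tending to one. For $i\in S(x)$, column $i$ has iid $\gN(0,1+\lambda)$ entries. W.o.p.\ all $|L_{w,i}|\le1$, so rounding adds at most $1$ to each partial sum. The process $\exp(\alpha\sum_{w\le t}L_{w,i})$ is a submartingale with final mean
\begin{align*}
\big[(1+\lambda)^{\alpha}(1-\alpha\lambda)\big]^{-n/2}=\exp\big(\alpha(\alpha+1)\tau/4+o(1)\big).
\end{align*}
Doob's inequality, a union bound over $S(x)$ and (A1) prove the claim.

Next we bound the growth of $b_t$. Fix $t$, and let $\mu$ be the measure of Lemma \ref{lemma:free} for time $t-1$ and block $w=w(t)$. Put $\phi_i=q_{i,t}\one\{q_{i,t}>u_1\}$. Only coordinates that are not exposed at time $t-1$ contribute to $b_t-b_{t-1}$. By (\ref{eqn:psi}) and Lemma \ref{lemma:free},
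\begin{align}\label{eqn:increment}
\E\big[f_{t-1}(x)\,(b_t(x)-b_{t-1}(x))\big]\le d^\delta\eta\Big(\E\sum_{i=1}^d\Xi_i+2d^{-3}\Big),
\end{align}
where
\begin{align*}
\Xi_i=\sum_{x'}\mu(x')\,\phi_i(x')\,\one\{i\in S(x'),\ i\text{ is free in }x'\}.
\end{align*}
Condition on $(\Pi_{t-1},Y^w)$. This fixes $\mu$ and all the matrices $G_{i,t}$. Since $\phi_i\le2\Lambda k$, we may assume (\ref{eqn:trace}) at negligible cost. By (A2), $u_1\ge d^\delta\Lambda(\rho^2d+J)$, so Lemma \ref{lemma:spread} applies with $u=u_1$. Write $\varepsilon=4\Lambda k(\beta+d^{-5})$ for its error term.

Call $i$ \emph{heavy} if $\tr G_{i,t}>W/B$, and \emph{light} otherwise. By (\ref{eqn:trace}), fewer than $B$ indices are heavy, and so their traces sum to at most $W$. The value $\phi_i(x')$ does not depend on $x'_i$. Deleting the free coordinate $i$ therefore gives $\Xi_i\le2\rho\sum_y\mu(y)\phi_i(y)$. By Lemma \ref{lemma:spread},
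\begin{align*}
\sum_{i\text{ heavy}}\Xi_i\le64\rho^2W+2d\varepsilon .
\end{align*}

Now let $i$ be light. Under the first alternative in (A3), $u_1\ge d^\delta(\Lambda+\rho W/B)$. The second claim of Lemma \ref{lemma:spread} then gives $\Xi_i\le\varepsilon$. Under the second alternative, apply the first claim separately to the restrictions of $\mu$ to $\{x'_i=1\}$ and $\{x'_i=-1\}$, viewed as measures on the other coordinates. This does not change which $j\ne i$ are free. Since $\sum_i\mu(x'_i\ne0)\le k$, we get
\begin{align*}
\sum_{i\text{ light}}\Xi_i\le32\rho kW/B+2d\varepsilon .
\end{align*}

Recall that $W=sd^{o(1)}$ and $\E\varepsilon\le d^{-4+o(1)}$. Under either alternative, (A2) and (A3) show that $\tau^2\,\E\sum_i\Xi_i\le d^{-9\delta+o(1)}$. Summing (\ref{eqn:increment}) over $t$ gives
\begin{align}\label{eqn:total}
\frac1{b_*}\,\E\sum_{t=1}^Tf_{t-1}(x)\,(b_t(x)-b_{t-1}(x))\le R\,d^{7\delta}\cdot d^{-9\delta+o(1)}\to0 .
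\end{align}
The terms of this sum are nonnegative. Suppose that $b_T(x)>b_*$ and no coordinate of $S(x)$ is ever flagged. Then $f_{t-1}(x)=1$ up to and including the first $t$ with $b_t(x)>b_*$, so the sum exceeds $b_*$. By (\ref{eqn:total}) and Markov's inequality, $\sP(f_T(x)=1)\to1$.

To finish, let $\mu$ be the measure of Lemma \ref{lemma:free} for time $T$ and any block. Take $G=\hat v\hat v^\top$ and $u=kd^{-\delta}$. Then $u\ge u_1$ and $u\ge d^\delta(\Lambda+\rho\tr G)$. The second claim of Lemma \ref{lemma:spread} gives
\begin{align*}
\sP\big(f_T(x)=1,\ \langle\hat v,x\rangle^2>u\big)\le4\Lambda k(\E\beta+d^{-5})/u\to0 .
\end{align*}
\end{proof}

It remains to check the assumptions of the proposition in our two settings.

\begin{proof}[Proof of Theorem \ref{thm:sub}]
An algorithm may ignore samples, and $\nu_->\kappa$. So we may assume $\kappa<\nu<\nu_-$, and then $1/k\le\tau\le1$ for large $d$. Let $\epsilon=\nu_--\nu$, choose $\delta<\min(\epsilon,\kappa)/20$, and take $\Gamma=d^\delta$. Then (A1) holds with $\alpha=2/\delta$. Up to factors $d^{o(1)}$,
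\begin{align*}
\tau\rho^2d&=d^{\,\nu-1+6\delta}, &\tau^2\rho^2s&=d^{\,2(\nu-1-\kappa+\sigma/2)+6\delta},\\
\tau&=d^{\,\nu-2\kappa}, &\tau\rho s/B&=d^{\,\nu-(1+2\kappa+\omega-\sigma)+4\delta}.
\end{align*}
Each exponent is at most $-\epsilon+6\delta<-14\delta$. So (A2) and the first alternative in (A3) hold, and Proposition \ref{prop:master} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(a)]
Here $\tau=(\gamma+o(1))\log d$. The assumption $\gamma<\gamma_*$ says that
\begin{align*}
\epsilon:=1-\sigma/2-\big(\sqrt\kappa+\sqrt\gamma/2\big)^2>0 .
\end{align*}
Choose $\delta<\min(\epsilon,\kappa)/20$, and take $\Gamma=d^{\gamma/4+\sqrt{\kappa\gamma}+\delta}$ and $\alpha=2\sqrt{\kappa/\gamma}$. The expression in (A1) equals $d^{-\alpha\delta+o(1)}$. Also $\rho=d^{-\sigma/2-\epsilon+3\delta+o(1)}$. Since $\sigma\ge1$ and $\omega\ge\sigma/2$,
\begin{align*}
\tau\rho^2(d+\tau s)\le d^{-2\epsilon+6\delta+o(1)},\qquad \tau^2\rho ks/B\le d^{-\epsilon+4\delta+o(1)} .
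\end{align*}
So (A2) and the second alternative in (A3) hold, and Proposition \ref{prop:master} applies.
\end{proof}

\paragraph{The algorithms.} From now on $x$ again has exactly $k$ nonzero entries. Let $\hat\Sigma$ be the sample covariance of a fresh batch of $n'$ samples. Since $\|\Sigma_x\|$ is bounded, Bernstein's inequality gives, for fixed unit vectors $a,b$ and $0<u\le n'$,
\begin{align}\label{eqn:bernstein}
\sP\Big(|a^\top(\hat\Sigma-\Sigma_x)b|>C\sqrt{u/n'}\Big)\le2e^{-u}.
\end{align}
Our algorithms store running sums of $d^{O(1)}$ terms, each of size $d^{O(1)}$ w.o.p. With $O(\log d)$ bits per number, the rounding errors can be made smaller than any fixed power of $1/d$. They do not affect the estimates below.

\begin{lemma}\label{lemma:search}
Suppose we are given a set $\gC\subset[d]$ that contains at least $r\ge1$ elements of $S(x)$. Let $n'=\lceil C_1k^2\log d/(r\theta^4)\rceil$, where $C_1$ is a large constant. Then one pass over $2n'$ fresh samples, with $O((|\gC|^2+d)\log d)$ bits, recovers $\pm x$ with probability tending to one. The running time is polynomial if $r$ is fixed.
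\end{lemma}

\begin{proof}
From the first $n'$ samples, store the $\gC\times\gC$ submatrix of $\hat\Sigma$. Maximize $y^\top\hat\Sigma y$ over vectors $y\in\{0,\pm1\}^d$ with exactly $r$ nonzero entries, all in $\gC$. There are at most $(2d)^r$ such vectors. By (\ref{eqn:bernstein}), with probability tending to one, they all satisfy
\begin{align*}
\big|y^\top\hat\Sigma y-r-\lambda\langle x,y\rangle^2\big|\le Cr\sqrt{r\log d/n'}\le\lambda r^2/4 .
\end{align*}
One of them has $\langle x,y\rangle=r$, so the maximizer has $|\langle x,y\rangle|\ge r/\sqrt2$.

From the next $n'$ samples, compute $(\hat\Sigma-I)y$ for this maximizer. By (\ref{eqn:bernstein}), with probability tending to one, it differs from $\lambda\langle x,y\rangle x$ by at most $C\sqrt{r\log d/n'}\le\lambda r/4$ in every coordinate. The signs of its $k$ entries of largest magnitude then give $\pm x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:super}]
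There are three cases. All statements below hold with probability tending to one.

Suppose $\nu>2\kappa$. Use half of the samples to compute the diagonal of $\hat\Sigma$. By (\ref{eqn:bernstein}) every entry has error $o(\lambda)$, so the index of the largest entry lies in $S(x)$. Apply Lemma \ref{lemma:search} to this single index, with $r=1$.

Suppose $1+\kappa-\sigma/2<\nu\le2\kappa$. Let $\gC$ consist of the first $\lceil d^{\sigma/2}\rceil$ coordinates, and let $r=\lfloor k|\gC|/(2d)\rfloor$. Then $r=d^{\kappa+\sigma/2-1+o(1)}\to\infty$, and $|\gC\cap S(x)|\ge r$ by Chebyshev's inequality. Lemma \ref{lemma:search} needs $d^{1+\kappa-\sigma/2+o(1)}/\theta^4=o(n)$ samples.

Suppose $\nu>1$. We use a version of the block power method of \citet{mitliagkas2013}. Let $c=(\nu-1)/3$, and split the samples into a large constant number of equal batches. Start from a uniformly random unit vector $y$, so that $|\langle y,v_0\rangle|\ge d^{-1/2-c/2}$. On each batch, compute
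\begin{align*}
\theta^{-2}(\hat\Sigma-I)y=\langle y,v_0\rangle v_0+e
\end{align*}
and normalize it to obtain the next $y$. By (\ref{eqn:bernstein}), both $\|e\|_\infty$ and $|\langle e,v_0\rangle|$ are at most $d^{-1/2-c}$, and so $\|e\|\le d^{-c}$. An overlap $a\ge d^{-1/2-c/2}$ is therefore replaced by one of at least
\begin{align*}
\frac{a/2}{a+d^{-c}}\ge\frac14\min(1,ad^c).
\end{align*}
After a constant number of batches the overlap is at least $1/4$. On the next batch, the signs of the $k$ entries of largest magnitude give $\pm x$, because $\|e\|_\infty=o(k^{-1/2})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(b)]
Choose $\gamma_1\in(\gamma_*,\gamma)$, and let $n_1=\lceil\gamma_1k^2\log d/\theta^4\rceil$ and $a=1-\sigma/2$. From the first $n_1$ samples compute
\begin{align*}
T_i=\frac{1}{\sqrt{2n_1}}\sum_{t=1}^{n_1}(X_{ti}^2-1),\qquad \gC=\big\{i:T_i>\sqrt{2a\log d}\big\}.
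\end{align*}
Write $X_t=\sqrt\lambda\,g_tx+z_t$, with independent $g_t\sim\gN(0,1)$ and $z_t\sim\gN(0,I)$. Expanding the square shows that, with probability tending to one and uniformly in $i$,
\begin{align*}
T_i=T_i^0+x_i^2\sqrt{(\gamma_1/2)\log d}+o(1),
\end{align*}
where the $T_i^0$ are iid standardized $\chi^2_{n_1}$ variables.

By Cram\'er's moderate deviation theorem, the upper tail of $T_i^0$ is asymptotic to the standard normal tail at levels $O(\sqrt{\log d})$. Hence, with probability tending to one, at most $d^{1-a}=d^{\sigma/2}$ coordinates outside $S(x)$ enter $\gC$. Since $\kappa<1/2\le\sigma/2$, this gives $|\gC|\le2d^{\sigma/2}$. Also with probability tending to one, $|\gC\cap S(x)|$ is bounded below by a binomial variable of mean
\begin{align*}
k\,d^{-(\sqrt a-\sqrt{\gamma_1}/2)_+^2+o(1)} .
\end{align*}
This mean tends to infinity because $\gamma_1>\gamma_*$. We may therefore apply Lemma \ref{lemma:search} with any fixed $r$. For $r>2C_1/(\gamma-\gamma_1)$, the remaining samples suffice.
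\end{proof}

\end{document}
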